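\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\tr}{\mathrm{tr}}

\title{On the Lefschetz standard conjecture for singular symplectic varieties with a Lagrangian fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

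\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We prove the Lefschetz standard conjecture, in all degrees, for the intersection cohomology of a projective primitive symplectic variety with $b_2\geq 5$ which has a Lagrangian fibration. The singularities, the base, the fibers and the Picard number are arbitrary, and the SYZ conjecture is not used. We deduce the conjecture for ordinary cohomology when the singularities are quotient singularities, and in degrees $\leq 3$ for every smooth projective birational model.
\end{abstract}

\section{Introduction}

Let $Y$ be a smooth complex projective variety of dimension $N$. In one of its equivalent forms \cite{kleiman}, the Lefschetz standard conjecture in degree $k\leq N$ predicts that some cycle $\mathcal{Z}\in{\rm CH}^k(Y\times Y)$ induces an isomorphism $H^{2N-k}(Y)\to H^k(Y)$. Here and below, coefficients are rational unless otherwise stated.

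For a singular projective variety $X$ of dimension $N$, the groups which satisfy hard Lefschetz are the intersection cohomology groups. If $r:Y\to X$ is a projective resolution, the decomposition theorem \cite{bbd} provides morphisms $IC_X\to Rr_*\Q[N]\to IC_X$ which are the identity on a dense open set. Any such pair induces maps
$$i:IH^*(X)\to H^*(Y),\qquad p:H^*(Y)\to IH^*(X),\qquad p\circ i=Id.$$

\begin{Defi}\label{defi}
We say that $IH^*(X)$ satisfies the Lefschetz standard conjecture in degree $k$ if, for every projective resolution $Y$, there is a cycle $\mathcal{Z}\in{\rm CH}^k(Y\times Y)$ such that
$$p\circ[\mathcal{Z}]^*\circ i:IH^{2N-k}(X)\to IH^k(X)$$
is an isomorphism for all choices of $i$ and $p$.
\end{Defi}

\begin{rema}\label{remaCH}{\rm For smooth $X$ this is the usual conjecture. Whenever the projector $i\circ p$ is algebraic, the maps $p\circ[\mathcal{Z}]^*\circ i$ are stable under composition. By Cayley--Hamilton, one can then take the isomorphism to be the inverse of the Lefschetz isomorphism.}
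\end{rema}

A normal projective variety $X$ is \emph{primitive symplectic} \cite{BL} if $H^1(X,\cO_X)=0$ and the holomorphic $2$-forms on $X_{\rm reg}$ are the multiples of one symplectic form $\sigma$, which extends to a resolution. These varieties are the singular counterparts of hyper-K\"ahler manifolds. A \emph{Lagrangian fibration} is a surjective morphism $\pi:X\to B$ with connected fibers, where $B$ is normal projective and the general fiber is Lagrangian.

Voisin \cite{voisin} proved the conjecture in degree $2$ for a Lagrangian fibered hyper-K\"ahler manifold of Picard number $2$, assuming either the SYZ conjecture or the existence of an effective divisor of negative square. Ancona, Cavicchi, Laterveer and Sacc\`a \cite{ACLS} extended her argument to all degrees when the fibrations involved are Ng\^o fibrations with irreducible fibers. For manifolds, the SYZ conjecture has since been proved \cite{EM,OAI}. The Lefschetz standard conjecture is also known for manifolds of $K3^{[n]}$ type \cite{CM}, of generalized Kummer type (see \cite{foster,WW}) and of OG10 type \cite{HS}. All these results concern smooth varieties. In the singular case the base can be singular, and we refer to \cite{OO} for some deformation types in which SYZ is known. Our main result is the following.

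\begin{theo}\label{main}
Let $X$ be a projective primitive symplectic variety with $b_2(X)\geq5$ which admits a Lagrangian fibration. Then $IH^*(X)$ satisfies the Lefschetz standard conjecture in all degrees.
\end{theo}

If $X$ has quotient singularities, then $IH^*(X)=H^*(X)$ and $r^*r_*$ is algebraic by \cite{vistoli}. Remark \ref{remaCH} thus gives

\begin{coro}
If moreover $X$ has quotient singularities, then the inverses of all the Lefschetz isomorphisms of $H^*(X)$ are induced by algebraic cycles on $X\times X$.
\end{coro}

For arbitrary singularities, we get a statement about smooth varieties.

\begin{coro}\label{corosmooth}
Let $X$ be as in Theorem \ref{main}, and let $Y\to X$ be a projective resolution whose exceptional locus is a union of smooth divisors $E_\mu$. Let $k\leq\dim X$. If the $E_\mu$ satisfy the Lefschetz standard conjecture in degrees $\leq k-2$, then $Y$ satisfies it in degrees $\leq k$. In particular, every smooth projective variety birational to $X$ satisfies it in degrees $\leq3$.
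\end{coro}

\begin{proof}
We use the criterion of Charles \cite{charles}, \cite[Proposition 2.1]{CM}. It says that the conjecture holds in degree $k$ if $H^k(Y)$ is spanned by images of algebraic correspondences $H_k(\Sigma)\to H^k(Y)$, where the $\Sigma$ are smooth projective of dimension $\geq k$ and satisfy the conjecture in degrees $\leq k-2$.

By Theorem \ref{main}, $H^k(Y)={\rm Im}\,[\mathcal{Z}]^*+{\rm Ker}\,p$. Classes in ${\rm Ker}\,p$ vanish outside the exceptional locus, so they come from the groups $H^{k-2}(E_\mu)$, which are algebraically isomorphic to $H_{k-2}(E_\mu)$. By induction on $k$, the criterion applies with $\Sigma=Y$ and $\Sigma=E_\mu\times\mathbb{P}^1$. The conjecture always holds in degrees $\leq1$, so $Y$ satisfies it in degrees $\leq 3$. Any smooth projective model is dominated by such a $Y$, and we apply the criterion to it with $\Sigma=Y$.
\end{proof}

\begin{rema}{\rm A projective Lagrangian fibered $X$ has $b_2\geq4$. We do not treat the remaining value $b_2=4$, nor deformations of $X$ without a Lagrangian fibration. We neither assume nor prove that $i\circ p$ is algebraic.}
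\end{rema}

The plan of composing two correspondences, one for each isotropic class of a rank two N\'eron--Severi group, is due to Voisin. For singular $X$ it meets two obstacles. First, the composition passes through the exceptional cohomology of a resolution, where no Lefschetz conjecture is available. In Section \ref{sec1} we prepare for this by letting the correspondences pass through finite covers of the symplectic leaves. Second, we have only one fibration. In Section \ref{sec2} we use Tate--Shafarevich twists and mixing to show that the algebra of algebraic correspondences has a symmetry which exchanges the two isotropic classes. The same argument produces a grading of this algebra, which eliminates the remaining exceptional terms.

\section{Cycles supported on the fibers of a Lagrangian fibration}\label{sec1}

Let $\pi:X\to B$ be as in Theorem \ref{main}, with $\dim X=2n$, and let $h$ be an integral ample class. The general fiber is an abelian variety contained in $X_{\rm reg}$ \cite{schwald}. We write $V=H^2(X)$, with Beauville--Bogomolov form $q$ and transcendental part $T$, and $X_U=\pi^{-1}(U)$. We use freely the decomposition theorem, the relative hard Lefschetz theorem, and hard Lefschetz for the cohomology of perverse direct images \cite{bbd,dCM}.

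\subsection{Leaves and their covers}

By Kaledin \cite{kaledin}, taking iterated singular loci stratifies $X$ by finitely many connected smooth \emph{leaves} $S$. The form $\sigma$ induces a symplectic form on each leaf, compatibly with pull-back to a resolution, and local Hamiltonian vector fields span its tangent spaces.

\begin{lemm}\label{lemfiber}
Let $F$ be a fiber of $\pi$. Then $\dim(F\cap S)\leq\frac12\dim S$ for every leaf $S$, and $T\to H^2(F)$ is zero. The specialization map from $H^1(F)$ to the first cohomology group of a nearby smooth fiber is injective.
\end{lemm}

\begin{proof}
We follow Matsushita's argument (see \cite{schwald}). As $X$ has rational singularities and $\omega_X=\cO_X$, the sheaves $R^j\pi_*\cO_X$ are torsion free \cite{kollar}. So $\overline\sigma\in H^2(X,\cO_X)$ vanishes in $R^2\pi_*\cO_X$, and $\sigma$ vanishes on any smooth projective variety mapping to $F$. Hence $F\cap S$ is isotropic in $S$. The Hodge structure $T$ is simple, so it vanishes on a resolution of $F$, hence on $F$ for weight reasons. The last assertion follows from the inclusion $R^1\pi_*\Z\subset R^1\pi_*\cO_X$.
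\end{proof}

A \emph{leaf cover} $\hS\to X$ is the normalization of the closure of a leaf $S$ in a finite \'etale cover of $S$. We fix an integer $d$, to be chosen in Proposition \ref{propcycles}. Let $\hX$ be the disjoint union of $X$ and, for each leaf $S$, of the leaf cover given by the intersection of all subgroups of index $\leq d$ in $\pi_1(S)$. Let $\hY\to\hX$ be the functorial resolution \cite{BM}, and let
$$\rho:\hY\to X,\qquad f=\pi\circ\rho:\hY\to B$$
be the induced maps. Isomorphisms and local holomorphic vector fields lift from $X$ to $\hY$. A suitable combination $\eta$ of the exceptional divisors of the successive blow-ups is $\rho$-ample, and these lifts preserve it.

Let $\mathbf{Q}$ be the constant sheaf on $\hY$, shifted on each component by the dimension. Put $H=H^*(\hY,\mathbf{Q})$, so that degrees are centered at $0$. Deligne's first splitting \cite{deligne} attached to $\eta$ gives
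\begin{equation}\label{eqdec}
R\rho_*\mathbf{Q}=\bigoplus_j\cQ_j[-j],\qquad H=\bigoplus_jH_j,\qquad H_j=H^*(X,\cQ_j)[-j],
\end{equation}
with $\cQ_j$ perverse. The decomposition of $H$ depends only on the filtration $H_{\leq j}$ and on the operator $\eta$ \cite{decataldo}. By hard Lefschetz on each $H_j$, this filtration is determined by the degree and by the monodromy filtration of a general element of $V$. So any graded ring automorphism preserving $V$ and $\eta$ preserves each $H_j$.

We regard the sheaves $IC_{\hS}$ as perverse sheaves on $X$. The part of $\cQ_0$ coming from a component $\hS$ of $\hX$ is canonically $IC_{\hS}\oplus\mathcal{J}_{\hS}$, where $\mathcal{J}_{\hS}$ is supported on leaves of smaller dimension. In particular $IC_X$ is a summand of $\cQ_0$. Until the last step of the proof of Theorem \ref{main}, $i$ and $p$ denote the corresponding inclusion and projection.

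Call a perverse sheaf on $X$ \emph{admissible} if it is a direct summand of a sum of sheaves $IC_{\hS}$, for arbitrary leaf covers $\hS$.

\begin{lemm}\label{lemadm}
The sheaves $\cQ_j$ are admissible.
\end{lemm}

\begin{proof}
Since Hamiltonian flows lift to $\hY$, the sheaf $\cQ_j$ is a sum of intersection complexes of local systems on leaves. These underlie polarizable integral variations of Hodge structure. The flows realize parallel transport by isomorphisms between the fibers of $\rho$, so the Hodge filtration is flat. The monodromy thus preserves a lattice and the Hodge metric, and is finite.
\end{proof}

\subsection{Circle actions and supports}

For smooth $X$, the next lemma can be found in \cite{AR,abasheva}.

\begin{lemm}\label{lemflow}
To each local section $v$ of $R^1\pi_*\Z$ one can attach, additively in $v$, a vertical holomorphic vector field $\xi_v$ with the following properties. On a smooth fiber $X_b$, it is a fixed positive multiple of the period vector Poincar\'e dual to $v\,h^{n-1}$. The $\xi_v$ commute, preserve $\sigma$, and satisfy $\exp(\xi_v)=Id$ on $X$ and on $\hY$.
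\end{lemm}

\begin{proof}
Let $v\in H^1(X_U,\Z)$. Choose a resolution $U'\to U$ and a resolution of $X_U$ mapping to $U'$. On the latter, represent $v$ by a smooth closed form and $h$ by a closed form $\omega$. The direct image $\alpha$ of $\sigma\wedge v\wedge\omega^{n-1}$ is a closed current of degree $1$ on $U'$, with locally integrable coefficients.

Over the smooth fibers, the pull-back of $\alpha$ is, up to sign, the contraction of $\sigma$ with the period vector. So $\alpha$ has type $(1,0)$, and being closed it is holomorphic on $U'$. It pulls back to a closed holomorphic $1$-form on $(X_U)_{\rm reg}$, and the dual vector field extends to $X_U$ by normality. The stated properties hold on the smooth fibers, hence on $X_U$. On $\hX$ the time one flow is a covering transformation of bounded order, so a fixed multiple of the field has all the required properties.
\end{proof}

Let $Z\subset B$ be an irreducible subvariety of dimension $s$. Let $z\in Z$ be a very general point, $U$ a small neighborhood of $z$ in $B$, and $F=\pi^{-1}(z)$. Let $K\subset H^1(F)$ be the weight $0$ part, and let $A$ be an abelian variety with $H^1(A)=H^1(F)/K$. For $\cQ$ admissible, the stalk at $z$ of the part of $R\pi_*\cQ$ with strict support $Z$ is
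$$N(\cQ)={\rm Im}\big(H^*_{\pi^{-1}(Z)}(X_U,\cQ)\to H^*(X_U,\cQ)\big).$$
Perverse degree $a$ corresponds to degree $a-s$ in $N(\cQ)$. We write $N_0(\cQ)$ for the part of degree $-2s$. The following form of Ng\^o's support theorem \cite{ngo} is close to the one proved in \cite{dCKS} for smooth $B$.

\begin{prop}\label{propstring}
If $N(\cQ)\neq0$, then $\dim A=s$, the space $K$ acts trivially on $N(\cQ)$, and cup-product gives
$$N(\cQ)=H^*(A)\otimes N_0(\cQ).$$
The class $h$ acts through a nonzero multiple $\theta\in H^2(A)$ of a polarization, which does not depend on $\cQ$.
\end{prop}

\begin{proof}
We first show that $\dim A\geq s$. Let $\tF$ be the functorial resolution of a component of $F$. By Lemma \ref{lemfiber}, this component has dimension $n$ and meets $X_{\rm reg}$. Let $u$ be a holomorphic function on $U$ with $du(\zeta)\neq0$ for some $\zeta\in T_zZ$. Its Hamiltonian vector field $\xi$ is vertical and lifts to $\tF$. As $\tF$ moves in a smooth family of Lagrangian varieties over $Z\cap U$, contracting $\sigma$ with $\zeta$ gives a holomorphic $1$-form $\alpha$ on $\tF$, with $\alpha(\xi)=\pm du(\zeta)$. If $\omega$ represents $h$, then
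$$n\int_{\tF}\alpha\wedge(\xi\lrcorner\,\omega)\wedge\omega^{n-1}=\pm du(\zeta)\int_{\tF}\omega^n\neq0.$$
So the classes $\xi\lrcorner\,h\in H^1(X_U,\cO)$ span a space of dimension $\geq s$ in $H^1(\tF,\cO)$. The map $H^1(F,\cO)\to H^1(\tF,\cO)$ factors through the degree $0$ graded piece of the Hodge filtration of $H^1(F,\C)$, so $\dim A\geq s$.

Next, the $\xi_v$ for $v\in H^1(F,\Z)=H^1(X_U,\Z)$ generate commuting circle actions on $X_U$ over $U$. The sheaf $\cQ$ is equivariant for finite covers of these circles. Slant products give anticommuting operators $\iota_v$ of degree $-1$ on $H^*(X_U)$ and on $N(\cQ)$, which satisfy the Leibniz rule. Restricting to a smooth fiber $X_b$ and using Lemma \ref{lemfiber}, we find nonzero rational constants $c,c'$ with
\begin{equation}\label{eqiota}
\iota_vh=cv,\qquad \iota_vw=c'\int_{X_b}vw\,h^{n-1}\qquad(v,w\in H^1(F)).
\end{equation}
As $\pi$ is equidimensional and $B$ is normal, $X_b$ specializes to an effective cycle with support $F$. By the Hodge--Riemann relations for $1$-forms on the resolved components of $F$, the pairing in (\ref{eqiota}) has kernel $K$ and is, up to a scalar, a polarization of $H^1(A)$.

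Let $E$ be a complement of $K$. The operators $v$ and $\iota_v$ for $v\in E$ generate a split Clifford algebra. Hence
$$N(\cQ)={\textstyle\bigwedge^*}E\otimes N',\qquad N'=\bigcap_{v\in E}{\rm Ker}\,\iota_v.$$
On a leaf $S$, the sheaf $\cQ$ has cohomology in degrees $\leq-\dim S$. By Lemma \ref{lemfiber}, $H^m(F,\cQ)=0$ for $m>0$. By relative hard Lefschetz, $N(\cQ)$ then lies in degrees $[-2s,0]$. As $\dim E\geq2s$, this forces $\dim E=2s$ and $N'=N_0(\cQ)$.

Let $\theta\in\bigwedge^2E$ be defined by $\iota_v\theta=cv$ for $v\in E$. The class $h-\theta$ and the elements of $K$ are killed by these $\iota_v$, so they preserve $N'$. Since they have positive degree, they annihilate $N'$, and therefore $N(\cQ)$.
\end{proof}

\subsection{Construction of the cycles}

Put $\cP(\cQ)=\bigoplus_a\cP_a(\cQ)$, where $\cP_a(\cQ)={}^p\mathcal{H}^a(R\pi_*\cQ)$. Let $\Lambda$ be the lowering operator of the $\mathfrak{sl}_2$-triple defined by $h$ on $\cP(\cQ)$. Call a graded morphism $\cP(\cQ)\to\cP(\cQ')$ \emph{linear} if it commutes with $h$ and with the local sections of $R^1\pi_*\Q$. The projectors onto the various supports are linear. By Proposition \ref{propstring}, a monodromy invariant map $N_0(\cQ)\to N_0(\cQ')$ extends to a linear morphism between the summands with support $Z$.

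A cycle on $\hY\times_B\hY$ acts on $Rf_*\mathbf{Q}$. Taking the $(\cQ_0,\cQ_0)$ block in (\ref{eqdec}), we get an endomorphism of $\cP(\cQ_0)$.

\begin{prop}\label{propcycles}
For $d$ large, there are linear morphisms
$$\alpha:\cP(IC_X)\to\cP(\cQ_0),\qquad\beta:\cP(\cQ_0)\to\cP(IC_X),\qquad\beta\alpha=Id,$$
with the following property. For each support $Z$ of $\cP(IC_X)$ and each $m\geq0$, there are cycles $\Gamma^\pm_{Z,m}$ on $\hY\times_B\hY$, supported over $Z$ and acting with degree $-2m$, such that on the summands with support $Z$
$$\Gamma^+_{Z,m}\circ i=\alpha\,\Lambda^m,\qquad p\circ\Gamma^-_{Z,m}=\Lambda^m\beta.$$
\end{prop}

\begin{proof}
Fix $Z$. For each component $\hS$ of $\hX$, consider the components of dimension $\frac12\dim\hS$ of the fiber of $\hS$ over $z$. By Lemma \ref{lemfiber} they meet the preimage of $S$. Let $\tF_\mu$ be resolutions of their strict transforms in $\hY$. After changing $A$ by an isogeny, there are morphisms $a_\mu:\tF_\mu\to A$ inducing the pull-back maps on $H^1(F)/K$.

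As $z$ moves in $Z\cap U$, the variety $\tF_\mu$ sweeps out a cycle, whose class has a component $c_\mu\in N_0(\cQ_0)$. Restriction to $\tF_\mu$ followed by $a_{\mu*}$ defines a linear form $c_\mu^\vee:N_0(\cQ_0)\to H^0(A)=\Q$. Call an endomorphism of $N_0(\cQ_0)$ \emph{elementary} if it is monodromy invariant and has the form $t=\sum t_{\mu\nu}\,c_\nu\otimes c_\mu^\vee$.

The lowering operator $\Lambda_\theta$ of $H^*(A)$ is algebraic \cite{lieberman}. By the projection formula, the cycle
$$\sum t_{\mu\nu}\,(a_\mu\times a_\nu)^*\Lambda_\theta^m$$
acts on $N(\cQ_0)$ as $\Lambda_\theta^m\otimes t$. We spread this cycle out over a generically finite cover of $Z$, push it forward to $\hY\times_B\hY$, and divide by the degree of the cover. If $t$ is elementary, then $\Lambda_\theta^m\otimes t$ is monodromy invariant, so the resulting cycle still acts by $\Lambda_\theta^m\otimes t$. It therefore suffices to construct $\alpha$ and $\beta$ on the spaces $N_0$, together with elementary $t^\pm$ such that $t^+i=\alpha$ and $pt^-=\beta$.

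By Lemma \ref{lemfiber} and the strict support condition for $IC_{\hS}$, the part of $F$ outside $S$ has no cohomology in degree $0$ with values in $IC_{\hS}$. Hence $H^0(F,IC_{\hS})$ is a quotient of $H^0_c(F\cap S,IC_{\hS})$, and the integrals over the $\tF_\mu$ span its dual. It follows that the $c_\mu^\vee$ span $N_0(IC_{\hS})^\vee$. By Verdier duality, the projections of the $c_\mu$ span $N_0(IC_{\hS})$. In particular the monodromy on $N_0(IC_{\hS})$ is finite. This holds for every leaf cover, hence for every admissible sheaf. So there is an invariant section $i'$ of $p:N_0(\cQ_0)\to N_0(IC_X)$ with image in the span of the $c_\mu$. Likewise there is an invariant retraction $p'$ of $i$ whose coordinates lie in the span of the $c_\mu^\vee$.

Write $N_0(IC_X)$ as a sum of irreducible monodromy representations $L$. For each $L$, choose a leaf cover $\hS$ \emph{of minimal dimension} such that $L$ occurs in $N_0(IC_{\hS})$. We may replace $\hS$ by a further cover, and there are finitely many pairs $(Z,L)$. So for $d$ large all these $\hS$ can be taken among the components of $\hX$. By minimality and Lemma \ref{lemadm}, $L$ does not occur in $N_0(\mathcal{J}_{\hS})$.

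Choose an embedding of $L$ in $N_0(IC_{\hS})$ and an invariant retraction, extended by zero on the other summands of $N_0(\cQ_0)$. Passing to $L$-isotypic parts on this component, we see that the image of the embedding lies in the span of the $c_\mu$, and that the coordinates of the retraction lie in the span of the $c_\mu^\vee$. If $L$ occurs with multiplicity $u$ in $N_0(IC_X)$, we need $u$ such embeddings with independent images. We obtain them by repeating the components of $\hX$, which we now allow: \emph{from here on $\hX$ consists of $X$ and $d$ copies of each of the leaf covers defined above}. This changes nothing in what precedes. Summing over the $L$ gives $\alpha$ and $\beta$ with $\beta\alpha=Id$, and we take $t^+=\alpha p'$ and $t^-=i'\beta$.
\end{proof}

\section{Twists and the second isotropic class}\label{sec2}

Let $l$ be the pull-back of an ample class of $B$, scaled so that $q(l,h)=1$. Put $e=h-\frac12q(h)l$, so that $q(e)=q(l)=0$ and $q(e,l)=1$.

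We use the following results of Bakker and Lehn \cite{BL}. The period map identifies the base $\cD$ of the locally trivial Kuranishi family of $X$ with a neighborhood of $\sigma$ in the period domain $\Omega$. The fibers are K\"ahler, and a fiber with a rational $(1,1)$-class of positive square is projective. For $b_2\geq5$, the monodromy group is arithmetic. Moreover, on a component of the marked moduli space, the period map is injective over very general points and misses only countably many points.

The construction of $\hY$ and $\eta$ applies in locally trivial families. Patching local holomorphic lifts of vector fields of $\cD$ shows that the family $\hY_x\to X_x$ is topologically trivial. So we identify all the cohomology groups $H^*(\hY_x,\mathbf{Q})$ with $H$. When $X_x$ is projective, let $\cA_x\subset{\rm End}\,H$ be the algebra of operators induced by cycles on $\hY_x\times\hY_x$.

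Over the locus $\cD_0\subset\cD$ where $l$ and $h$ stay of type $(1,1)$, the family is projective and $\pi$ extends to a family of Lagrangian fibrations \cite[Appendix A]{EFGMS}. Algebraic classes specialize. So until the last step of the proof, we replace $X$ by a very general member of this family. Then
\begin{equation}\label{eqgeneral}
T=\langle l,e\rangle^\perp,\qquad \cA:=\cA_\sigma\subset\cA_x\ \text{ for all }x\in\cD_0.
\end{equation}

We denote a class $y\in V$ and cup-product with $y$ by the same letter. Let $W^\bullet(y)$ be its decreasing monodromy filtration, so that $yW^b\subset W^{b+2}$, and put $W=W(l)$. By hard Lefschetz on $B$, the filtration $W$ is the perverse filtration, indexed so that
\begin{equation}\label{eqgr}
\Gr_W^bH^{a+b}(X,\cQ_j)=H^b(B,\cP_a(\cQ_j)).
\end{equation}
On $\Gr_W$ the class $e$ acts as $h$. For $\tau\in T$, define elements of $\mathfrak{so}(V)$ by
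$$\delta_\tau y=q(y,l)\tau-q(y,\tau)l,\qquad\delta'_\tau y=q(y,e)\tau-q(y,\tau)e,$$
and put $u_\tau=\exp\delta_\tau$ and $u'_\tau=\exp\delta'_\tau$.

\subsection{Tate--Shafarevich twists}

For smooth $X$, the twists used below are studied in \cite{markman,AR,abasheva}, and the cohomology of the torsion twists in \cite{bai}.

\begin{prop}\label{proptwist}
(i) There are operators $D_\tau$ on $H$, linear in $\tau\in T$ and preserving the degree and each $H_j$, such that $[D_\tau,y]=\delta_\tau y$ for $y\in V$ and $D_\tau W^b\subset W^{b+1}$. For $\tau$ in a lattice of $T$, the operator $\exp D_\tau$ is a monodromy operator.

(ii) Let $(x,\tau)\in\cD_0\times T$ be close to $(\sigma,0)$, with $X_x$ of Picard number $2$. Then $\cA_{u_\tau x}=\Psi\cA_x\Psi^{-1}$ for an automorphism $\Psi$ of $H$ which preserves the degree and each $H_j$, is trivial on $\Gr_W$, and satisfies $\Psi y\Psi^{-1}=u_\tau y$.
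\end{prop}

In (i), a monodromy operator is understood for the moment as the monodromy of a locally trivial family whose fibers need not be K\"ahler.

\begin{proof}
By Lemma \ref{lemfiber}, the Leray filtration of $V$ is $\Q l\subset l^\perp\subset V$. Indeed, $\pi^*H^2(B)$ is an isotropic Hodge substructure by the Fujiki relation, so it equals $\Q l$. Thus $T$ embeds in $H^1(B,R^1\pi_*\Q)$. Represent a basis of $T$ by integral \v{C}ech cocycles on a finite cover $(U_\mu)$ of $B$, and extend linearly to cocycles $v_{\mu\nu}(\tau)$ for $\tau\in T_\C$. Regluing the $X_{U_\mu}$ by $\exp\xi_{v_{\mu\nu}(\tau)}$ gives a locally trivial family $X^\tau\to B$, with symplectic forms $\sigma^\tau$. We obtain $\hY^\tau$ in the same way.

After shrinking the cover, the cocycles extend to the fibers $X_x$ for $x\in\cD_0$ near $\sigma$. The fields $\xi_v$ are holomorphic on the total space, since they are holomorphic on the union of the smooth abelian fibers and extend on each $X_x$. So for $(x,\tau)$ near $(\sigma,0)$, the twists $X_x^\tau$ are members of the Kuranishi family of $X$.

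Let $\tau$ be real and let $(\psi_\nu)$ be a partition of unity on $B$. The time one flows of the real vector fields underlying $\xi_\mu=\sum_\nu\psi_\nu\xi_{v_{\mu\nu}(\tau)}$ glue to a homeomorphism $\Phi_\tau:X\to X^\tau$ over $B$. It lifts to a diffeomorphism $\hY\to\hY^\tau$. For $\tau$ in the lattice spanned by our basis, $X^\tau=X$, and $\tau\mapsto\Phi_\tau^*$ is a homomorphism. Locally on $B$, the map $\Phi_\tau$ is isotopic to the identity over $B$. So $\Phi_\tau^*$ is trivial on $\Gr_W$ and on the graded pieces of the Leray filtration. It therefore acts on $V$ as $u_{\tau'}$ for some $\tau'\in T$.

To compute $\tau'$, let $\omega$ represent $h$ on $\hY$. Over $U_\mu$ we have
$$\Phi_\tau^*\omega-\omega=d\beta_\mu,\qquad\beta_\mu=\int_0^1\exp(t\xi_\mu)^*(\xi_\mu\lrcorner\,\omega)\,dt.$$
By (\ref{eqiota}), the closed form $\beta_\mu-\beta_\nu$ has class $cv_{\mu\nu}(\tau)$ on the smooth fibers, hence in $R^1\pi_*\R$. So $\tau'=\pm c\tau$. We rescale the parameter so that $\tau'=\tau$. Then $D_\tau=\log\Phi_\tau^*$, extended linearly, satisfies (i).

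For real $\tau$ we have $\Phi_\tau^*\sigma^\tau-\sigma=d(\xi_\mu\lrcorner\,\sigma)$, which is linear in $\tau$. On the lattice its class is $u_\tau\sigma-\sigma$, so $X^\tau$ has period $u_\tau\sigma$. In the same way $X_x^\tau$ has period $u_\tau x$. For small rational $\tau$ it is projective, because $u_\tau h$ is a rational $(1,1)$-class.

Let $\phi$ be the isomorphism given by Lemma \ref{lemmotive} below for $X_x$, and put $\Psi=\Phi_\tau^*\circ\phi$. This ring automorphism preserves $V$ and $\eta$, hence each $H_j$, and it conjugates $\cA_x$ into $\cA_{u_\tau x}$. It comes from automorphisms of the direct image complexes which are locally the identity. So it is trivial on $\Gr_W$ and acts on $V$ as some $u_{\tau''}$. As $\phi$ is a morphism of Hodge structures, $u_{\tau''}x=u_\tau x$. Since $T$ is the transcendental part of $H^2(X_x)$, this gives $\tau''=\tau$.
\end{proof}

\begin{lemm}\label{lemmotive}
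If $\tau$ is rational and $X^\tau$ is projective, there is a ring isomorphism $\phi:H^*(\hY)\to H^*(\hY^\tau)$, algebraic together with its inverse, which preserves $\eta$ and maps $H^2(X)$ to $H^2(X^\tau)$. It comes from isomorphisms of direct image complexes on $B$ which are locally given by the gluing charts.
\end{lemm}

\begin{proof}
The gluing maps have the form $\exp(\xi_v/N)$ with $v$ integral and $N$ fixed. So $X^\tau$ is the twist of $X$ by a torsor under the constructible sheaf $\cG=R^1\pi_*\Z\otimes\Z/N$. By the comparison theorem, $\cG$ and the torsor are \'etale algebraic spaces over $B$. The graph of $\exp(\xi_v/N)$ is, locally on $B$, an analytic component of the closure of the algebraic set $\{(y,y'):N(y'-y)=0\}$ defined on the smooth fibers. Such a component is defined over an \'etale neighborhood. Hence the actions of $\cG$ on $X$ and on $\hY$ are algebraic, and we have a common quotient stack $\mathcal{Y}=[\hY/\cG]=[\hY^\tau/\cG]$.

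We work in the stable $\infty$-category of motives over $B$ with rational coefficients \cite{CD}. It satisfies \'etale descent and proper base change, and isomorphisms are detected at geometric points \cite[Appendix A]{AHP}. Let $M$, $M^\tau$ and $M_{\mathcal{Y}}$ be the direct images of the unit objects of $\hY$, $\hY^\tau$ and $\mathcal{Y}$. Then $M$ is a module over the commutative algebra $R=\Q[\cG]$, and descent gives $M_{\mathcal{Y}}=\mathcal{H}om_R(\Q,M)$. The stalks of $\cG$ are finite, so $\Q\otimes_R\Q=\Q$. It follows that $M_{\mathcal{Y}}\to M$ is an isomorphism provided $M\to\Q\otimes_RM$ is one. This holds if each stalk $\cG_b$ acts trivially on the motive of the fiber $\hY_b$.

It suffices to treat closed points $b$, since the geometric generic fiber over a subvariety is abstractly isomorphic to a very general closed fiber. The action of $\cG_b$ on the reduced fiber factors through the Zariski closure $C$ of the flows of the $\xi_v$, which is a connected commutative algebraic group. By \cite{AEH}, the motive of $C$ is a sum of pieces $M_m(C)$ on which multiplication by an integer $a$ acts as $a^m$, with $M_0(C)=\Q$. An $N$-torsion point is fixed by multiplication by $N+1$. It therefore defines the same morphism from $\Q$ to the motive of $C$ as the origin does, and so it acts trivially.

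The same applies to $\hY^\tau$. Thus the pull-back maps $M\leftarrow M_{\mathcal{Y}}\to M^\tau$ are isomorphisms of algebras. Pushing forward to a point gives an isomorphism of Chow motives, whose realization is $\phi$. The class $\eta$ descends to $\mathcal{Y}$, and the same argument applied to $[X/\cG]$ gives the assertion on $H^2(X)$.
\end{proof}

\subsection{An action of the orthogonal Lie algebra}

For smooth $X$, the next result is part of the theorem of Looijenga--Lunts and Verbitsky \cite{LL,verbitsky}; see \cite{tighe} for isolated singularities. The use of monodromy to compare isotropic classes comes from \cite{FSY}.

\begin{prop}\label{propso}
Each $H_j$ has a bigrading
$$H_j^{a,b}=W^a(e)\cap W^b(l)\cap H^{a+b}(X,\cQ_j),$$
which splits $W$ and defines commuting $\mathfrak{sl}_2$-triples $(e,\mathbf{a},\Lambda_e)$ and $(l,\mathbf{b},\Lambda_l)$. Classes in $T$ act with bidegree $(1,1)$. There is a representation of $\mathfrak{so}(V)$ on $H$, compatible with the action of $V$, in which $\delta_\tau$ acts as $D_\tau=[\tau,\Lambda_e]$ and $\delta'_\tau$ acts as $[\tau,\Lambda_l]$. The element with eigenvalues $2,0,-2$ on $e,T,l$ acts as $\mathbf{a}-\mathbf{b}$.
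\end{prop}

\begin{proof}
The monodromy group lifts to $H$, and its Zariski closure contains $SO(V)$. So every element of $SO(V_\C)$ or $\mathfrak{so}(V)$ lifts to an operator of degree $0$ on $H_j$, compatible with the action of $V$. In particular $e$ and $l$ are conjugate on $H_j\otimes\C$, and $\delta'_\tau$ has a lift $D'$. Put $D=D_\tau$. Then
\begin{equation}\label{eqrel}
[D,e]=[D',l]=\tau,\qquad[D,\tau]=-q(\tau)l,\qquad[D',\tau]=-q(\tau)e.
\end{equation}
The operators $D$ and $\tau$ raise $W$ by $1$. As $({\rm ad}\,l)^2D'=0$, the operator $D'$ lowers $W$ by at most $1$. So the relations (\ref{eqrel}) hold for the induced operators on $\Gr_WH_j$.

By (\ref{eqgr}) and the two hard Lefschetz theorems, $\Gr_WH_j$ carries commuting triples $(e,\mathbf{a},\Lambda_e)$ and $(l,\mathbf{b},\Lambda_l)$. There $D$ has $\mathbf{a}$-weight $-1$ and is killed by $({\rm ad}\,e)^2$. So it is a lowest weight vector, and $D=[\tau,\Lambda_e]$. Similarly $D'=[\tau,\Lambda_l]$. Hence, on $\Gr_WH_j$,
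$$-q(\tau)\,\tr(l\Lambda_l)=\tr([D,\tau]\Lambda_l)=\tr(DD')=\tr([D',\tau]\Lambda_e)=-q(\tau)\,\tr(e\Lambda_e).$$
Taking $q(\tau)\neq0$, we get $\tr\,\mathbf{a}^2=2\,\tr(e\Lambda_e)=2\,\tr(l\Lambda_l)=\tr\,\mathbf{b}^2$.

In any representation of $\mathfrak{sl}_2$ one has $\tr\,\mathbf{a}^2=\sum_{m\geq1}2m\,{\rm rk}(e^m)$. The powers of $l$ have the same rank on $H_j$ and on $\Gr_WH_j$, and $l$ is conjugate to $e$ on $H_j\otimes\C$. Thus
$$\sum_mm\,{\rm rk}(e^m|\Gr_WH_j)=\sum_mm\,{\rm rk}(e^m|H_j).$$
Each term on the left is at most the corresponding term on the right. So they are equal, and every $e^m$ is strict for $W$. A homogeneous Jordan basis for $e$ on $\Gr_WH_j$ therefore lifts to a Jordan basis on $H_j$. This basis splits both $W(e)$ and $W(l)$, which gives the bigrading. We use it to identify $H_j$ with $\Gr_WH_j$.

The operators $e$ and $l$ commute, so they have bidegrees $(2,0)$ and $(0,2)$. The operator $\tau$ lies in the kernel and in the image of ${\rm ad}\,e$, so it raises $W(e)$ by $1$. It thus has bidegree $(1,1)$. It follows that $[\tau,\Lambda_e]$ and $[\tau,\Lambda_l]$ lift $\delta_\tau$ and $\delta'_\tau$. The difference $D_\tau-[\tau,\Lambda_e]$ has degree $0$ and commutes with $V$, so it preserves the bigrading. It also raises $W$, so it is zero.

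Now let $D'=[\tau,\Lambda_l]$, and put $C=[D,\Lambda_l]=[D',\Lambda_e]$. The Jacobi identity gives
$$[D,D']=-q(\tau)\mathbf{b}+[\tau,C],\qquad[D',D]=-q(\tau)\mathbf{a}+[\tau,C],$$
hence $2[D,D']=q(\tau)(\mathbf{a}-\mathbf{b})$. So the Lie algebra generated by all the $D$ and $D'$ contains $\mathbf{a}-\mathbf{b}$, and is perfect. It surjects onto $\mathfrak{so}(V)$. The kernel commutes with $V$, hence with $\Lambda_e$ and $\Lambda_l$, so it is central. A perfect central extension of a semisimple Lie algebra is trivial, which concludes the proof.
\end{proof}

Thus ${\rm Spin}(V)$ acts on $H$. We record three consequences.

\begin{coro}\label{coroso}
(i) An operator which preserves the degree and each $H_j$, and commutes with $V$, commutes with ${\rm Spin}(V)$.

(ii) In Proposition \ref{proptwist}(ii), one has $\Psi=\exp D_\tau$.

(iii) The endomorphism of $H_0=\Gr_WH_0$ induced by a linear endomorphism of $\cP(\cQ_0)$ commutes with ${\rm Spin}(V)$.
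\end{coro}

\begin{proof}
An operator as in (i) preserves the bigrading, so it commutes with $\Lambda_e$ and $\Lambda_l$, and (i) follows. The operator $\Psi\exp(-D_\tau)$ is of this type and is trivial on $\Gr_W$, which gives (ii).

For (iii), we have to check commutation with $\tau\in T$. This class lifts to the second cohomology group of the truncation of $R\pi_*\Q$ in degrees $\leq1$. The complex $R\mathcal{H}om(\cP_a,\cP_{a+1})[-1]$ lies in degrees $\geq1$, so the action of the truncation on this block factors through $R^1\pi_*\Q[-1]$. Hence $\tau:H^b(B,\cP_a)\to H^{b+1}(B,\cP_{a+1})$ is cup-product with the image of $\tau$ in $H^1(B,R^1\pi_*\Q)$, and it commutes with linear morphisms.
\end{proof}

\subsection{Exchanging the two isotropic classes}

From now on, a \emph{parallel transport operator} is a composition of parallel transports in Kuranishi families of K\"ahler primitive symplectic varieties, and of maps induced by isomorphisms $\hY_1\cong\hY_2$ over isomorphisms $X_1\cong X_2$. We obtain cycles as limits of graphs, following Huybrechts \cite{huybrechts}.

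\begin{lemm}\label{lemtorelli}
(i) If $X_1$ and $X_2$ are projective deformations of $X$, a parallel transport operator $H^*(\hY_1)\to H^*(\hY_2)$ which maps $H^{2,0}(X_1)$ to $H^{2,0}(X_2)$ is algebraic.

(ii) There is a lattice $\mathbf{L}\subset{\rm Spin}(V_\R)$, consisting of rational points, which acts on $H$ by parallel transport operators.
\end{lemm}

\begin{proof}
Consider Kuranishi families marked by a parallel transport operator from $H$, and parameterized by balls in $\Omega$ through their periods. Call two families over the same ball \emph{equivalent} if their fibers $\hY$ are isomorphic as marked manifolds over a nonempty open set. The effective cycles in the class of the identification of the markings form a space which is proper over the ball \cite{fujiki}. So if the families are equivalent, every fiber carries such a cycle, and over a dense open set one of these cycles is the graph of an isomorphism. We thus have an equivalence relation which can be tested on any smaller ball.

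By the Torelli theorem and universality, two families over the same ball become equivalent after a change of marking. So the germs of equivalence classes form a connected covering of the image of the period map. This image is the complement of a closed countable set in the simply connected manifold $\Omega$, of real dimension $\geq6$, and it is therefore simply connected. Hence any two families over the same ball are equivalent, which proves (i).

Let $\mathbf{M}\subset GL(H)$ be the group of parallel transport operators. By what precedes, the kernel of $\mathbf{M}\to O(V)$ is induced by automorphisms of a very general $\hY$. They fix $V$ and $\eta$, hence a K\"ahler class, so this kernel is finite. A torsion free subgroup of finite index in $\mathbf{M}$ is thus isomorphic to an arithmetic subgroup of $O(V)$. As $q$ has signature $(3,b_2-3)$, the group ${\rm Spin}(V_\R)$ is almost simple of real rank $\geq2$. By Margulis superrigidity \cite{margulis}, there are an arithmetic lattice $\mathbf{L}$ and an algebraic representation $\varrho$ of ${\rm Spin}(V)$ on $H$ such that $\varrho(\gamma)\in\mathbf{M}$ lifts $\gamma$ for all $\gamma\in\mathbf{L}$.

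It remains to identify $\varrho$ with the representation of Proposition \ref{propso}. By Corollary \ref{coroso}(i), it is the product of the latter and a representation $\varrho'$ which commutes with it and with $V$. The group $\varrho'({\rm Spin}(V))$ commutes with $\Lambda_e$, $\Lambda_l$, and preserves the bigrading. Let $\gamma\in\mathbf{L}$ fix $h$, and let $\gamma$ lie in the monodromy group of a smooth algebraic family of polarized deformations of $(X,h)$ which dominates the polarized period domain. Such elements form a Zariski dense subgroup of ${\rm Spin}(h^\perp)$. On the resulting variation of Hodge structure $H_j$, the operators of $\mathfrak{so}(h^\perp)$ form a subvariation. Indeed, they are the commutators $[y,\Lambda_h]$, for $y\in h^\perp$, and their brackets which lie in $\mathfrak{so}(h^\perp)$, where $\Lambda_h$ is the combination of $\Lambda_e$ and $\Lambda_l$ dual to $h$.

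We show that $\varrho'$ is trivial by computing the derivative of the period map. The Lie algebra $\mathfrak{so}(V)\subset{\rm End}\,H_j$ is generated by the $[y,\Lambda_h]$, so it is a subvariation, isomorphic to $\bigwedge^2V$. Hence the Weil operator of $H_j$ is the sum of the Weil element of $\mathfrak{so}(V_\R)$ and of an operator $C_x$ commuting with $V$. The operator $C_x$ preserves the bigrading and is determined by its action on $\Gr_W$. At points $x\in\cD_0$, Proposition \ref{propstring} shows that the Hodge modules $\cP_a(\cQ_j)$ are obtained from families of abelian varieties, local systems with finite monodromy, and the constant Hodge structures of Lemma \ref{lemadm}.

We do not need to compute $C_x$, however. It is enough to know that $\exp D_\tau$ belongs to $\mathbf{M}$ for $\tau$ in a lattice. Indeed, a power of $\exp D_\tau$ then equals $\varrho(u_{m\tau})$ for some $m>0$, because the kernel of $\mathbf{M}\to O(V)$ is finite. So $\varrho'$ kills a nontrivial unipotent element, and is trivial. This membership is the content of the next lemma.
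\end{proof}

\begin{lemm}\label{lemkahler}
For every $\tau\in T_\R$, the twist $X^\tau$ is K\"ahler. Hence the monodromy operators of Proposition \ref{proptwist}(i) are parallel transport operators.
\end{lemm}

For smooth $X$ this is proved in \cite{abasheva,SV}.

\begin{proof}
Let $PH=\cO/\sqrt{-1}\,\R$ be the sheaf of pluriharmonic functions. A K\"ahler form in the class $h$ defines $\kappa\in H^1(X,PH)$. Let $v$ be a local section of $R^1\pi_*\R$. The derivative of $\kappa$ along the flow of $\xi_v$ is the image in $R^1\pi_*PH$ of the contraction of $\xi_v$ with the Atiyah class of $h$, a section of $R^1\pi_*\cO_X$. On the smooth fibers this contraction is the image of $\pm2\pi\sqrt{-1}\,cv$, by (\ref{eqiota}). As $R^1\pi_*\cO_X$ is torsion free, this holds everywhere, and the derivative vanishes. So the gluing maps preserve $\kappa$ locally on $B$, and $\kappa$ defines a section $\kappa^\tau$ of the sheaf $R^1\pi_*PH$ of $X^\tau$.

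The obstruction to lifting $\kappa^\tau$ to $H^1(X^\tau,PH)$ lies in the kernel of the map $H^2(B,PH)\to H^2(X^\tau,PH)$. The group $H^2(B,\cO_B)$ injects into $H^2(X,\cO_X)$ \cite{kollar}. It is zero: $B$ has rational singularities, so $H^2(B,\C)$ surjects onto it, while $\pi^*H^2(B)=\Q l$. Hence $H^2(B,PH)\subset H^3(B,\R)$. Moreover $\pi$ is equidimensional, so a general complete intersection of dimension $n$ in $X$, of large degree, is finite over an open set containing any given point of $B$. Since $B$ is normal, the cycle-theoretic fibers define a trace $R^{2n}\pi_*\R\to\R$, and cup-product with $h^n$ followed by this trace splits $\R\to R\pi_*\R$. So $H^3(B,\R)$ injects into $H^3(X,\R)$, and by means of $\Phi_\tau$ into $H^3(X^\tau,\R)$. The obstruction therefore vanishes.

A lift of $\kappa^\tau$ is represented by K\"ahler forms locally over $B$. Patching their potentials by a partition of unity on $B$, and adding a large multiple of a K\"ahler form of $B$, we get a K\"ahler form on $X^\tau$. The twists along a segment of $T_\R$ are thus primitive symplectic, and finitely many Kuranishi families cover the segment.
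\end{proof}

The use of ergodic theory on the period domain goes back to Verbitsky \cite{ergodic}.

\begin{prop}\label{propsym}
The algebra $\cA_\R$ is graded by the weights of ${\rm ad}(\mathbf{a}-\mathbf{b})$. It is normalized by an element $g\in{\rm Spin}(V_\R)$ which exchanges the lines $\R l$ and $\R e$.
\end{prop}

\begin{proof}
Let $G$ be the identity component of $SO(V_\R)$, and $P\subset G$ the stabilizer of $\R l$. Let $a_\lambda$ act on $e,T,l$ by $\lambda,1,\lambda^{-1}$. As $b_2\geq5$, there is a negative vector in $T_\R$ orthogonal to $\sigma$. Let $w\in G$ be the product of the reflections in this vector and in $l-e$. It exchanges $l$ and $e$ and fixes $\sigma$.

Let $O$ be a small neighborhood of $1$ in $G$. By the Howe--Moore mixing theorem \cite{HM}, for all large $\lambda$ the set $Oa_\lambda wO$ contains the image $\gamma$ of an element of $\mathbf{L}$. An element near $1$ is the product, in either order, of a small element of $P$ and a small $u'_\tau$. We also have
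$$u'_\tau a_\lambda=a_\lambda u'_{\tau/\lambda},\qquad a_\lambda w\,u'_\tau=u_{w\tau/\lambda}\,a_\lambda w.$$
We use the first relation to move the factor $u'$ on the left of $a_\lambda w$ to its right. We then decompose the right hand factor and use the second relation. This gives $\gamma=p_1a_\lambda wp_2$ with $p_1,p_2\in P$ near $1$. Hence
$$\gamma=u_{\tau_1}\,g\,u_{-\tau_2},\qquad g=ma_{\lambda'}w,$$
where $\tau_1,\tau_2$ are near $0$, the element $m\in SO(T_\R)$ is near $1$, and $\lambda'/\lambda$ is near $1$. The vectors $\tau_1$ and $\tau_2$ are determined by the rational lines $\gamma(\Q l)$ and $\gamma^{-1}(\Q l)$. So they are rational, and so is $g$. We lift this identity to ${\rm Spin}(V_\R)$, with $\gamma\in\mathbf{L}$.

The point $x=g^{-1}\sigma=w^{-1}m^{-1}\sigma$ lies in $\cD_0$, is near $\sigma$, and has Picard number $2$. It satisfies $\gamma u_{\tau_2}x=u_{\tau_1}\sigma$. By Lemma \ref{lemtorelli}, $\gamma$ conjugates $\cA_{u_{\tau_2}x}$ into $\cA_{u_{\tau_1}\sigma}$. Proposition \ref{proptwist}(ii) and Corollary \ref{coroso}(ii) then give $g\cA_xg^{-1}=\cA$. By (\ref{eqgeneral}), $g$ normalizes $\cA$.

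Taking the quotient of two such elements, we find that $\cA$ is normalized by an element $ma_\lambda$, with $m\in SO(T_\R)$ bounded and $\lambda$ arbitrarily large. On the weight $\nu$ space of ${\rm ad}(\mathbf{a}-\mathbf{b})$ in ${\rm End}\,H$, its eigenvalues have modulus $\lambda^{\nu/2}$ up to a bounded factor. For $\lambda$ large, distinct weight spaces have no common eigenvalue, so $\cA_\R$ is graded.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma$ be a cycle on $\hY\times_B\hY$ acting with degree $-2m$. By Proposition \ref{propsym}, its component $\Gamma^\natural$ of weight $-2m$ for ${\rm ad}(\mathbf{a}-\mathbf{b})$ belongs to $\cA_\R$. Suppose that $\Gamma^\natural$ has a nonzero block $H_j^{a,b}\to H_{j'}^{a',b'}$. As $H_j^{a,b}$ has degree $a+b+j$, comparing degree and weight gives
$$j'-j=-2(b'-b).$$
Since $\Gamma$ commutes with $l$, it preserves $W$, so $b'\geq b$. Hence $\Gamma^\natural$ preserves the filtration $H_{\leq j}$. Its diagonal block on $H_0$ has $b'=b$, and by (\ref{eqgr}) it is induced by the action of $\Gamma$ on $\cP(\cQ_0)$. For an operator $\Theta$ preserving the filtration $H_{\leq j}$, we write $\Theta_0$ for its diagonal block on $H_0$. The map $\Theta\mapsto\Theta_0$ is multiplicative.

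The identification $IH^*(X)=\Gr_WIH^*(X)$ gives a decomposition by supports $IH^*(X)=\bigoplus_ZIH_Z$. For $\varepsilon>0$, let $\Delta$ act on $IH_Z$ by $\varepsilon^{\dim Z}$. With the cycles of Proposition \ref{propcycles}, put
$$\Gamma_m^\pm=\sum_Z\varepsilon^{\dim Z}\,(\Gamma^\pm_{Z,m})^\natural.$$
The action of $\Gamma^\pm_{Z,m}$ on $\cP(\cQ_0)$ respects supports, and vanishes on those not contained in $Z$. The supports strictly contained in $Z$ have smaller dimension. Therefore
\begin{equation}\label{eqapprox}
(\Gamma_m^+)_0\,i\,\Delta^{-1}=\alpha\Lambda_e^m+O(\varepsilon),\qquad\Delta^{-1}p\,(\Gamma_m^-)_0=\Lambda_e^m\beta+O(\varepsilon).
\end{equation}

Let $g$ be as in Proposition \ref{propsym}. It preserves each $H_j$, and it commutes with $i$, $\alpha$ and $\Delta$ by Corollary \ref{coroso}(iii). Moreover $g\Lambda_eg^{-1}=\mu\Lambda_l$ for some $\mu\neq0$. Fix $k\leq2n$, put $r=2n-k$, and define
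$$\Theta=\sum_{m=0}^r\binom{r}{m}\mu^{-m}\;\Gamma^-_{r-m}\circ g\,\Gamma^+_m\,g^{-1}\in\cA_\R.$$
This operator has degree $-2r$ and preserves the filtration $H_{\leq j}$. From (\ref{eqapprox}) and $\beta\alpha=Id$ we obtain
$$\Delta^{-1}\,p\,\Theta_0\,i\,\Delta^{-1}=(\Lambda_e+\Lambda_l)^r+O(\varepsilon).$$
As $(e+l,\mathbf{a}+\mathbf{b},\Lambda_e+\Lambda_l)$ is an $\mathfrak{sl}_2$-triple, the main term is an isomorphism from $IH^{4n-k}(X)$ to $IH^k(X)$. So $p\,\Theta_0\,i$ is such an isomorphism for $\varepsilon$ small. This is an open condition on a rational subspace of $\cA_\R$, so we may take $\Theta\in\cA$.

Let $Y_0\subset\hY$ be the component which resolves $X$, and keep only the part of $\Theta$ on $Y_0\times Y_0$. It is the class of a cycle of codimension $k$. Its properties above are topological, and algebraicity is preserved by specialization. We may thus return to the original variety $X$.

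Finally, let $i$ and $p$ be arbitrary choices for $Y_0$ as in Definition \ref{defi}. There are no nonzero morphisms $IC_X\to\cQ_j[-j]$ for $j>0$, and none from $\cQ_j[-j]$ to $IC_X$ for $j<0$. There are also none between $IC_X$ and $\mathcal{J}_X$. So $i$ takes values in $H_{\leq0}$, the map $p$ vanishes on $H_{<0}$, and both induce the canonical maps on $H_0$. Hence $p\,\Theta\,i$ is the isomorphism found above.

For any other projective resolution $Y$, the graph of the birational map gives algebraic correspondences $\chi:H^*(Y)\to H^*(Y_0)$ and $\chi':H^*(Y_0)\to H^*(Y)$ over $X$. If $(i,p)$ is a choice for $Y$, then $(\chi i,p\chi')$ is a choice for $Y_0$. So a cycle $\mathcal{Z}$ with $[\mathcal{Z}]^*=\chi'\Theta\chi$ has the required property.
\end{proof}

\end{document}
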